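\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cH{\mathcal H}\def\cI{\mathcal I}
\def\cN{\mathcal N}\def\cQ{\mathcal Q}\def\cR{\mathcal R}\def\cS{\mathcal S}
\def\cU{\mathcal U}\def\cV{\mathcal V}\def\IZ{\mathbb Z}\def\IR{\mathbb R}
\def\hM{\widehat M}

\begin{document}

\title{Markov Partitions and Thermodynamic Formalism for Non-uniformly Hyperbolic Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We develop the thermodynamic formalism of the geometric potentials $-t\log J^uT$ for piecewise analytic planar billiards that satisfy Wojtkowski's hyperbolicity condition and have a mixing Liouville measure. The walls may be dispersing, flat or focusing, and may form corners and cusps. The Bunimovich stadium is the basic example. For every $t\in(0,1)$ there is exactly one equilibrium state among all invariant measures. It is Bernoulli, fully supported and exponentially mixing, and it has a countable first-return Markov partition with exponential tails. The pressure is real analytic on $(0,1)$. This range is optimal, since a parabolic periodic orbit forces a first order phase transition at $t=1$. For uniformly hyperbolic tables the results extend beyond $t=1$. The proofs use no one-step expansion, complexity bound or homogeneity strips.
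\end{abstract}

\tableofcontents

\section{Introduction}

The ergodic theory of chaotic billiards began with Sinai's dispersing tables \cite{Si70} and Bunimovich's stadium \cite{Bu79}. Wojtkowski \cite{W86} traced the hyperbolicity of both to one geometric condition, which allows dispersing, flat and focusing walls. The Liouville measure of such tables has been studied in depth (cf.~\cite{BSC90,CM06,DM17}). Its correlations decay exponentially for Sinai billiards \cite{Y98}. They decay only polynomially for the stadium and for tables with cusps \cite{CZ05,CM07}, where an orbit can go a long time almost without expansion.

Thermodynamic formalism places the Liouville measure in a family, namely the equilibrium states of the potentials $-t\log J^uT$. Chen, Wang and Zhang \cite{CWZ} constructed first-return Markov partitions for uniformly hyperbolic maps with singularities under a one-step expansion condition. Using the inducing schemes of \cite{PSZ16}, they obtained equilibrium states for $t$ near $1$, unique among liftable measures. They named non-uniformly hyperbolic systems as a further goal.

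The strongest later result for $t>0$ is due to Baladi and Demers \cite{BD22}. For finite horizon Sinai billiards they proved existence, uniqueness, exponential mixing and analyticity on an interval $(0,t_*)$ with $t_*>1$. Their proof uses uniform expansion and a linear bound on the complexity of the singularities. The case $t=0$ was treated for these tables in \cite{BD20,Ca24,CD26}, and very recently for the stadium by Parmenter \cite{Pa26}. Lima and Matheus \cite{LM18} coded the adapted hyperbolic measures of more general billiards, but a coding alone gives neither existence nor uniqueness. To our knowledge, both were open for every $t\in(0,1)$ for the stadium and for tables with cusps.

In this paper we settle the whole interval $(0,1)$ for Wojtkowski tables with mixing Liouville measure (Theorem~\ref{thm:bil}). In particular, the slow mixing of the stadium at $t=1$ is replaced by exponential mixing at every $t\in(0,1)$. For Sinai billiards our range of $t$ contains that of \cite{BD22}, and corners are allowed. We do not treat $t\le0$, and we do not classify the equilibrium states at the right endpoint of the range.

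There are three steps. First, the growth lemma is replaced by a topological observation: the pairs (past, future) whose cell touches the singular set form a planar graph, so they carry little pressure. Second, at most times an orbit sees only tempered bad behaviour in both time directions, and orbit segments between such times can be freely concatenated. Third, an area estimate shows that all the Markov structures obtained in this way communicate, which gives uniqueness.

Several ideas come from earlier work. The first step is motivated by the pruning front picture \cite{CGP88}. Pressure gaps are used as in \cite{Bz09,CT16}, and the construction of towers from good times follows the ideas of \cite{Pi11,Cl18}. Our threshold for $t$ is analogous to those in \cite{PR11,BD22}. The third step combines the tail estimate of the local ergodic theorem (cf.~\cite{LW95}) with a use of infinitely many parallel leaves reminiscent of \cite{BCS22}.

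Section~\ref{sec:ass} lists the assumptions and the results. Section~\ref{sec:thin} contains the counting estimates, and Section~\ref{sec:markov} constructs the product sets. Sections~\ref{sec:pf1} and~\ref{sec:pf2} prove the two abstract theorems. Section~\ref{sec:bil} verifies the assumptions for billiards.

\section{Assumptions and Main Results}\label{sec:ass}

Let $M$ be a finite disjoint union of bounded open rectangles in $\IR^2$. All lengths are measured in the $\ell^1$ norm. A vector $\xi$ is \emph{increasing} if $\xi_1\xi_2\ge0$, and \emph{decreasing} if $\xi_1\xi_2\le0$. Two points of a rectangle are in \emph{increasing position} if their difference is increasing, and a curve is increasing if any two of its points are in increasing position. The decreasing notions are analogous. The length of a curve of either type is the distance between its endpoints. A subset of a rectangle is \emph{$+$convex} (resp.\ \emph{$-$convex}) if, with any two points in increasing (resp.\ decreasing) position, it contains the closed box they span.

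Let $D_a$, $a\in\cA$, be finitely or countably many disjoint, nonempty, connected open subsets of $M$ whose union has full area. Let $F$ be an injective map from this union to $M$ which is a $C^2$ diffeomorphism on each $D_a$, and let $R:\cA\to\{1,2,\dots\}$. We study the tower map $T$ on
\[
\hM=\{(x,j):\ x\in D_a,\ 0\le j<R(a)\},
\]
which moves one level up and sends $(x,R(a)-1)$ to $(Fx,0)$. We identify $M$ with the ground level. For billiards, $T$ is the collision map and $F$ is its first return to the curved walls.

A point $x$ \emph{follows} a string of letters $a_{[i,j]}=a_i\cdots a_j$ if $F^kx\in D_{a_k}$ for $i\le k\le j$. A \emph{word} is a string that some point follows. For a word $w=a_{[0,n)}$ we write $|w|=n$ and $R(w)=\sum R(a_k)$, and $D_w$ is the set of points following it. The letters $C,c$ denote positive constants that may change from line to line.

\subsection{Assumptions}

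If $A$ or $-A$ is an invertible matrix with nonnegative entries, put
\[
\kappa(A)=\kappa^+(A)=\min_{\xi\text{ increasing}}\frac{\|A\xi\|}{\|\xi\|},\qquad
\kappa^-(A)=\min_{\xi\text{ decreasing}}\frac{\|A^{-1}\xi\|}{\|\xi\|}.
\]
Both quantities are supermultiplicative.

\medskip\noindent\textbf{(H1) Invariant cones.} On each $D_a$, one of $\pm DF$ has nonnegative entries, and $\kappa^\pm(DF)\ge1$. The letters are divided into \emph{neutral} and \emph{strict} ones, and at least one is strict. At each point of a strict domain, all entries of $DF$ are nonzero and $\kappa^\pm(DF)>1$.

\medskip\noindent\textbf{(H2) Smooth invariant measure.} $T$ preserves a mixing probability measure $m$ whose restriction to $M$ is $\omega\,dx$. The function $\omega$ is positive and Lipschitz on each rectangle. For some $b\ge1$,
\[
\|DF(x)\|+\|D^2F(x)\|\le C\bigl(R(a)/\omega(Fx)\bigr)^b,\qquad x\in D_a.
\]

\noindent\textbf{(H3) Singularities.}
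\begin{itemize}
\item[(1)] Each $D_a$ is $+$convex and each $FD_a$ is $-$convex.
\item[(2)] Let $S_\eps$ be the set of points $x\in D_a$, $a\in\cA$, at which there starts a curve $\Gamma\subset D_a$ that leaves every compact subset of $D_a$ and has $|\Gamma|+|F\Gamma|<\eps$. Then $m(S_\eps)\le C\eps$.
\end{itemize}

\noindent\textbf{(H4) Neutral orbits.} The number of letters with $R(a)=n$ is at most $e^{o(n)}$. So is the number of words with $R(w)=n$ that consist of neutral letters. Invariant measures carried by the neutral letters have zero entropy.

\medskip
Condition (H3)(1) is a form of the usual alignment and continuation of singular curves. Nothing is assumed about how many singular curves meet at a point, and the expansion need not be uniform.

\subsection{Statement of Results}

Invariant measures are always carried by points with complete orbits. For a $T$-invariant probability $\mu$, let $h(\mu)$ be its entropy and put
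\[
\lambda(\mu)=\lim_{n\to\infty}\frac1n\int_M\log\kappa(DF^n)\,d\mu\in[0,\infty],\qquad
P(t)=\sup_\mu\bigl(h(\mu)-t\lambda(\mu)\bigr).
\]
Once an orbit has read a strict letter, $\kappa(DF^n)$ and $\|DF^n\|$ differ along it by a bounded factor. So $\lambda(\mu)$ is the positive Lyapunov exponent $\int\log J^uT\,d\mu$, defined without any integrability assumption. An \emph{equilibrium state} is a measure attaining the supremum. By ergodic decomposition it suffices to consider ergodic measures.

For a word put $\kappa^\pm(w)=\inf_{D_w}\kappa^\pm(DF^{|w|})$. Let $\chi=0$ if $R$ is unbounded, and otherwise let
\[
\chi=\liminf_{R(w)\to\infty}\frac{\log\kappa(w)}{R(w)}.
\]
Then $\lambda(\mu)\ge\chi\ge0$ for every $\mu$. Define
\[
t_c=\sup\{t>0:\ P(t)>-t\chi\}.
\]

\begin{theorem}\label{thm:eq}
Assume (H1)--(H4).
\begin{itemize}
\item[(1)] $P(1)=0$, and $P(t)\ge(1-t)\lambda(m)>0$ for $0<t<1$. Hence $t_c=1$ if $\chi=0$, and $t_c>1$ if $\chi>0$.
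\item[(2)] For each $t\in(0,t_c)$ there is exactly one equilibrium state $\mu_t$. It has positive entropy and full support.
\item[(3)] $P$ is real analytic on $(0,t_c)$, and $P'(t)=-\lambda(\mu_t)$.
\end{itemize}
\end{theorem}

For $x\in D_a$ let $d(x)$ be the distance from $x$ to $\partial D_a$. A bounded function $f$ on $\hM$ is an \emph{observable} if, for some $\theta>0$,
\begin{equation}\label{obs}
|f(x,j)-f(y,j)|\le C\bigl(R(a)\|x-y\|/d(x)\bigr)^\theta,\qquad x,y\in D_a.
\end{equation}

\begin{theorem}\label{thm:markov}
Assume (H1)--(H4) and let $t\in(0,t_c)$. There are a set $\cR^*\subset M$ of positive $\mu_t$-measure, a countable set $\cI$, and a H\"older bijection $\pi:\cI^\IZ\to\cR^*$ with the following properties.
\begin{itemize}
\item[(1)] \textbf{Markov first return.} $\pi$ conjugates the shift to the first return map of $T$ to $\cR^*$. The return time $R(w)$ depends only on the zeroth symbol $w$. Thus the sets $T^j\pi[w]$, $0\le j<R(w)$, form a Markov partition mod $\mu_t$.
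\item[(2)] \textbf{Exponential tails.} The induced measure is a Gibbs measure. The return time has an exponential tail, and its values have greatest common divisor $1$.
\item[(3)] \textbf{Statistical properties.} $\mu_t$ is Bernoulli, and $\mu_t\{(x,j):d(x)<\eps\}\le C\eps^c$. Observables have exponential decay of correlations and satisfy the central limit theorem, with a possibly zero variance.
\end{itemize}
\end{theorem}

Wojtkowski tables are defined in Subsection~\ref{sec:tables}. They include all semi-dispersing tables whose walls are flat or have nonvanishing curvature, with corners and cusps allowed. They also include Bunimovich's tables. For a billiard, $P(t)$ is the supremum over all invariant measures carried by orbits that avoid corners and tangencies.

\begin{theorem}\label{thm:bil}
Let $T$ be the collision map of a Wojtkowski table with mixing Liouville measure. Suppose that the walls are real analytic or, more generally, that they are $C^3$ and the counting bounds in (H4) hold. Then the conclusions of Theorems~\ref{thm:eq} and~\ref{thm:markov} hold, and all H\"older functions on the collision space are observables.

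If moreover $\inf_\mu\lambda(\mu)=0$, for instance if there is a parabolic periodic orbit, then $t_c=1$, $P=0$ on $[1,\infty)$, and $P$ is not differentiable at $1$.
\end{theorem}

Mixing of the Liouville measure is an assumption here, as is mixing of the SRB measure in \cite{CWZ}. It is a theorem for Sinai billiards, the stadium and broad classes of other tables \cite{Si70,Bu79,CM06,DM17}. The bouncing ball orbits of the stadium are parabolic, so we obtain the following unconditional statement.

\begin{corollary}
For every Bunimovich stadium, $P$ is positive and real analytic on $(0,1)$, vanishes on $[1,\infty)$, and has a corner at $t=1$. For each $t\in(0,1)$ the equilibrium state is unique, fully supported, Bernoulli, and exponentially mixing for H\"older functions.
\end{corollary}

\section{Cells and Thin Families}\label{sec:thin}

\subsection{Geometry of Cells}

\begin{lemma}\label{lem:cell}
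Let $w$ be a word of length $n$.
\begin{itemize}
\item[(1)] $D_w$ is $+$convex and homeomorphic to the plane, and $F^nD_w$ is $-$convex.
\item[(2)] If $w=uv$, then any two points $x,y$ of $F^{|u|}D_w$ are joined inside this set by a curve of length
$\|x-y\|\le C/\min\{\kappa^-(u),\kappa(v)\}$.
\item[(3)] $\int_{D_w}\|DF^n\|\,dm\le C$.
\end{itemize}
\end{lemma}

\begin{proof}
A connected open $+$convex set is the region between the graphs of two non-increasing functions over an interval. So it is homeomorphic to the plane, and any two of its points are joined inside it by an increasing or a decreasing curve. The same conclusions hold for $-$convex sets.

Let $U$ be $-$convex and $V$ be $+$convex, both connected and open. If $x,y\in U\cap V$ are in increasing position, the curve joining them in $U$ lies in their box, hence in $V$. The decreasing case is symmetric. So $U\cap V$ is connected, by curves of length $\|x-y\|$.

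We prove (1) by induction. The set $FD_{aw}=FD_a\cap D_w$ is connected by the previous paragraph. Let $x,y\in D_{aw}$ be in increasing position and let $z$ lie in their box. The increasing broken line $xzy$ lies in $D_a$, and its image is increasing. So $Fz$ lies in the box of $Fx$ and $Fy$, and $z\in D_{aw}$. The $-$convexity is proved in the same way with $F^{-1}$.

For (2), take $U=F^{|u|}D_u$ and $V=D_v$. If the joining curve is increasing, $F^{|v|}$ stretches it by at least $\kappa(v)$ to an increasing curve, whose length is bounded. If it is decreasing, use $F^{-|u|}$.

Finally, each horizontal or vertical section of $D_w$ is an interval whose image under $F^n$ has bounded length. Integrating gives (3).
\end{proof}

\subsection{Weights and Pressure}

Let $\Omega=\{(t,p):t>0,\ p>-t\chi\}$. For $(t,p)\in\Omega$ put
\[
\phi(w)=\phi_{t,p}(w)=\kappa(w)^{-t}e^{-pR(w)},\qquad Z_n=Z_n(t,p)=\sum_{|w|=n}\phi(w).
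\]
The \emph{weight} of a family of words is the sum of $\phi$ over it. We have
\begin{equation}\label{sub}
\phi(uv)\le\phi(u)\phi(v),\qquad \phi(w)\le Ce^{-cR(w)},
\end{equation}
locally uniformly in $\Omega$. By (H4), $Z_1<\infty$. Hence
\[
\Pi(t,p)=\lim\tfrac1n\log Z_n=\inf\tfrac1n\log Z_n
\]
exists. It is convex, and it decreases in $p$ with slope at most $-1$.

\begin{lemma}\label{lem:ent}
Let $\mu$ be ergodic and $\nu=\mu(\cdot\,|M)$.
\begin{itemize}
\item[(1)] The partition $\{D_a\}$ has finite $\nu$-entropy, and its entropy rate is $h_\nu(F)$.
\item[(2)] $h(\mu)-t\lambda(\mu)-p\le\mu(M)\,\Pi(t,p)$ on $\Omega$.
\item[(3)] $0<\lambda(m)\le h(m)<\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The entropy is finite because $\int R\,d\nu=1/\mu(M)$ and $\sum e^{-R(a)}<\infty$. By (H4) we may assume that $\nu$ charges a compact subset $Y$ of a strict domain. Suppose that $x$ visits $Y$ infinitely often in both time directions, and that $y\ne x$ has the same itinerary. If they are in increasing position, the segment $xy$ follows their common future. The lengths of its images are bounded and non-decreasing, yet they grow by a fixed amount at each visit to $Y$. This is impossible. For decreasing position, iterate backwards. So the partition generates.

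(2) Jensen's inequality gives $\sum_{|w|=n}\nu(D_w)\log\bigl(\phi(w)/\nu(D_w)\bigr)\le\log Z_n$. Use $\kappa(w)\le\kappa(DF^n)$ on $D_w$, divide by $n$, and apply Abramov's formula.

(3) Take $\mu=m$. By Jensen's inequality on each cell and Lemma~\ref{lem:cell}(3),
\[
\int\log\|DF^n\|\,d\nu\le C-\sum_{|w|=n}\nu(D_w)\log\nu(D_w).
\]
So $\lambda(m)\le h(m)$. Also $\lambda(m)\ge\int_M\log\kappa(DF)\,dm>0$.
\end{proof}

It follows that $\Pi$ and $P$ are finite and convex, hence continuous, and that $P(t)\ge(1-t)\lambda(m)$. The function $P(t)+t\chi$ is non-increasing, so it is positive exactly on $(0,t_c)$.

\emph{From now on fix $t\in(0,t_c)$.} By Lemma~\ref{lem:ent}(2), $\Pi(t,\cdot)$ is positive just to the right of $-t\chi$. So it has a unique zero $p$, and
\begin{equation}\label{root}
P(t)\le p,\qquad 1\le Z_n\le e^{o(n)}.
\end{equation}

\subsection{Thin Families}

A family of words is \emph{thin} if its members of length $n$ have weight at most $Ce^{-cn}$. Finite unions of thin families are thin. By \eqref{sub} and (H4), the words made of neutral letters form a thin family.

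\begin{lemma}\label{lem:thin}
Let $\cB$ be thin.
\begin{itemize}
\item[(1)] For each $\beta>0$ there is $L$ such that the following family is thin: the words $w$ in which at least $\beta|w|$ letters are covered by disjoint subwords that belong to $\cB$ and have length at least $L$.
\item[(2)] $\cB$ is thin for the weights $\phi_{t',p'}$ whenever $(t',p')$ is close to $(t,p)$.
\item[(3)] Suppose that $P(t)=p$ and that $\mu$ is an ergodic equilibrium state. Then for $\mu$-a.e.\ $x\in M$, only finitely many initial words of the itinerary of $x$ lie in $\cB$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $c$ be the exponent of $\cB$, and put
\[
G=\sum_{n\ge0}e^{-c\beta n/4}Z_n,\qquad B_L=\sum_{v\in\cB,\ |v|\ge L}\phi(v)e^{c|v|/2}.
\]
Then $G<\infty$, and $GB_L<1$ for large $L$. Cut $w$ into the $\cB$-subwords and the gaps between them. This bounds the sum of $\phi(w)e^{c\beta|w|/4}$ over our family by $G\sum_k(GB_L)^k$.

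(2) Write $(t',p')=(1-s)(t,p)+s(t'',p'')$, with $s$ small and $(t'',p'')$ in a fixed compact subset of $\Omega$. H\"older's inequality bounds the new weight by $(Ce^{-cn})^{1-s}Z_1(t'',p'')^{sn}$.

(3) Let $w$ be the initial word of length $n$. The theorems of Shannon--McMillan--Breiman, Kingman and Birkhoff give $\mu(D_w)\le e^{cn/2}\phi(w)$ for a.e.\ $x$ and all large $n$. Apply the Borel--Cantelli lemma.
\end{proof}

In particular, words containing a $\cB$-subword of proportional length form a thin family.

A \emph{window} of radius $r\ge1$ is a word $w=uav$ with $|u|=|v|=r$. Its \emph{central cell} is $X(w)=F^rD_w\subset D_a$. The window is \emph{safe} if the closure of $X(w)$ lies in $D_a$. The next lemma takes the place of the growth lemma.

\begin{lemma}\label{lem:planar}
The unsafe windows form a thin family.
\end{lemma}

\begin{proof}
Fix $a$ and $r$. Form a bipartite graph by joining the past $u$ to the future $v$ when $uav$ is an unsafe window. We claim that every finite subgraph is planar.

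The sets $U_u=F^rD_{ua}$ are disjoint connected open subsets of $D_a$, and so are the sets $V_v=D_{av}$. The central cell $U_u\cap V_v$ is connected. Choose a point $x_{uv}$ in it for each edge of the subgraph. For each $u$, join the points $x_{uv}$ by a finite polygonal tree in $U_u$. For each $v$, join them by such a tree in $V_v$. Since $D_a$ is homeomorphic to the plane, some closed disc $E\subset D_a$ contains all these trees in its interior.

An unsafe central cell is not contained in $E$. So it contains a path in $E$ from $x_{uv}$ that first meets $\partial E$ at its endpoint $y_{uv}$. The points $y_{uv}$ are distinct. Glue two copies of $E$ along the boundary to form a sphere. Draw the tree of $u$ and its paths in the first copy, and the tree of $v$ and its paths in the second. We get one connected set for each vertex, and these sets meet only at the points $y_{uv}$, one for each edge. This proves the claim.

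A planar bipartite graph has at most twice as many edges as vertices. Apply this to the vertices of weight greater than $s$, and integrate over $s>0$:
\[
\sum_{\text{edges}}\min\{\phi(u),\phi(v)\}\le4Z_r.
\]
By \eqref{sub}, $\max\{\phi(u),\phi(v)\}\le Ce^{-cr}$. Summing over $a$, the unsafe windows of radius $r$ have weight at most $CZ_1Z_re^{-cr}=e^{-cr+o(r)}$.
\end{proof}

\subsection{Good Windows}

\begin{lemma}\label{lem:hyp}
There are $\eta_0>0$ and a finite set $\cH$ of safe windows with strict central letter such that the words $w$ with fewer than $2\eta_0|w|$ occurrences of members of $\cH$ form a thin family.
\end{lemma}

\begin{proof}
Consider words of length $\ell=3r$ that contain no safe window of radius $r$ with strict centre. Either the middle third is neutral, or the word contains an unsafe window of radius $r$. So for large $r$ these words have weight at most $e^{-c\ell}$, with $c$ independent of $r$. Since $Z_\ell<\infty$, there is a finite set $\cH$ of such safe windows for which the words of length $\ell$ avoiding $\cH$ have weight at most $2e^{-c\ell}$.

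Fix $r$ so large that $2(2e^{-c\ell}Z_\ell)^{1/2}<1$. Cut a long word into $k$ blocks of length $\ell$ and a remainder. The words in which at least half of the blocks avoid $\cH$ have weight at most $C2^k(2e^{-c\ell}Z_\ell)^{k/2}$. Take $2\eta_0=1/(4\ell)$.
\end{proof}

The centre of an occurrence of a member of $\cH$ is called a \emph{hyperbolic position}. At such positions the orbit lies in a fixed compact subset of the strict domains. So there is $\alpha>0$ such that a word $v$ with at least $\eta_0|v|$ hyperbolic positions has $\kappa^\pm(v)\ge e^{2\alpha|v|}$. Put $\gamma=\alpha/(20b)$. A window $w=uav$ of radius $r$ is \emph{good} if
\begin{itemize}
\item[(G1)] it is safe;
\item[(G2)] each of $u$ and $v$ has at least $\eta_0r$ hyperbolic positions;
\item[(G3)] $R(a)\le e^{\gamma r}$, and $\omega\ge e^{-\gamma r}$ on $X(w)$.
\end{itemize}

\begin{lemma}\label{lem:good}
The windows that are not good form a thin family.
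\end{lemma}

\begin{proof}
Conditions (G1), (G2) and the bound on $R(a)$ fail only on thin families, by Lemmas~\ref{lem:planar} and~\ref{lem:hyp}, \eqref{sub} and (H4). Under (G2), the diameter of $X(w)$ is at most $Ce^{-2\alpha r}$. Since $\omega$ is Lipschitz, it remains to treat windows with $\omega\le2e^{-\gamma r}$ throughout $X(w)$.

Fix $\sigma>0$ with $(t-\sigma,p)\in\Omega$. Then fix $\gamma'\in(0,1)$ with $\max\{1,Z_1(t-\sigma,p)\}^{\gamma'}\le e^{\sigma\gamma/4}$. Outside a thin family, there is a hyperbolic position among the last $\gamma'r$ letters of $u$. Write $u=u'u''$, where $u''$ begins at that position.

For a point following $w$, let $B$ be the derivative along $u''$. Up to sign, its first factor lies in a compact set of matrices with positive entries. Also $|\det B|$ is the ratio of the values of $\omega$ at the two ends. Therefore
\[
\kappa(B)\ge c\|B\|\ge c|\det B|^{1/2}\ge ce^{\gamma r/2}.
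\]
Since also $\kappa(B)\ge\kappa(u'')$, we get
\[
\phi(w)\le Ce^{-\sigma\gamma r/2}\,\phi(u')\,\phi_{t-\sigma,p}(u'')\,\phi(av).
\]
The sum of the right side is at most $e^{-\sigma\gamma r/4+o(r)}$.
\end{proof}

\section{Hyperbolic Product Sets and the Connecting Lemma}\label{sec:markov}

\subsection{Regular Times and Distortion}

In a finite or infinite sequence of letters, let $\rho_j$ be the least radius of a good window centred at $j$, or $\infty$ if there is none. Fix an integer $L$, the \emph{level}. A position $k$ is \emph{regular} if
\begin{equation}\label{reg}
\rho_j\le r:=L+\lfloor|j-k|/2\rfloor
\end{equation}
for every $j$ such that $[j-r,j+r]$ fits inside the sequence. Let $\cR$ be the set of points of $M$ whose itinerary is regular at time $0$. It increases with $L$.

\begin{lemma}\label{lem:reg}
There is $L_0$ such that the following holds for $L\ge L_0$. The family $\cN$ of words in which at least half of the positions are not regular is thin. If $P(t)=p$, then every ergodic equilibrium state charges $\cR$.
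\end{lemma}

\begin{proof}
Each non-regular position is within $2r$ of the centre of a window of some radius $r\ge L$ that is not good. Select disjoint ones among these windows greedily, in order of decreasing radius. Every non-regular position is then within $4r$ of the centre of a selected window of radius $r$. So the selected windows cover at least one eighth of a word in $\cN$. Apply Lemmas~\ref{lem:good} and~\ref{lem:thin}(1).

By Lemma~\ref{lem:thin}(3) and Birkhoff's theorem, for each $k_0$ the points satisfying \eqref{reg} for $k=0$ and $|j|\le k_0$ have $\mu(\cdot\,|M)$-measure at least $1/2$. These sets decrease to $\cR$.
\end{proof}

From now on $L\ge L_0$, and constants may depend on $L$. An interval $[n_1,n_2]$ is a \emph{regular block} if
\[
\rho_k\le L+\Delta_k/2\quad\text{for } k\in[n_1,n_2],\qquad \Delta_k:=\min\{k-n_1,n_2-k\}.
\]
This property depends only on $a_{[n_1-L,n_2+L]}$. Three facts are immediate from the definitions.
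\begin{itemize}
\item[(R1)] The union of two adjacent regular blocks is a regular block. So is the intersection of two overlapping ones.
\item[(R2)] Two regular positions at distance at least $L$ from the ends of the sequence bound a regular block.
\item[(R3)] If a position cuts the block in (R2) into two regular blocks, then it is regular.
\end{itemize}

\begin{lemma}\label{lem:tile}
Let $\Delta\ge0$ be a $1$-Lipschitz function on $[j,k]$ with $\rho_i\le L+\Delta_i/2$ there. Then
\[
\kappa^\pm(a_{[j,k)})\ge c\,e^{\alpha(k-j-\min\{\Delta_j,\Delta_k\})}.
\]
\end{lemma}

\begin{proof}
Start at $i=j$. While $i+\rho_i<k$, the right half of the good window at $i$ contributes a factor $e^{2\alpha\rho_i}\ge e^{\alpha(\rho_i+1)}$, and we move to $i+\rho_i+1$. When we stop, $k-i\le L+(\Delta_k+k-i)/2$, so $k-i\le2L+\Delta_k$. This gives the bound with $\Delta_k$. For $\Delta_j$, move leftwards from $k$ using left halves.
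\end{proof}

\begin{lemma}\label{lem:dist}
There is $\beta>0$ with the following property. Let $[n_1,n_2]$ be a regular block, and let $x,y$ follow $a_{[n_1-L,n_2+L]}$. Let $A_k,A_k'$ be the nonnegative matrices $\pm DF$ at $F^kx,F^ky$. Take any nonnegative unit vectors at time $n_1$, and let $\xi_k,\xi_k'$ be their normalized images at time $k$. Then for $n_1\le k<n_2$,
\[
\|F^kx-F^ky\|+\|\xi_k-\xi_k'\|+\Bigl|\log\frac{\|A_k\xi_k\|}{\|A_k'\xi_k'\|}\Bigr|\le Ce^{-\beta\Delta_k}.
\]
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:cell}(2) and~\ref{lem:tile}, the points $F^kx$ and $F^ky$ are joined by a curve of length at most $Ce^{-\alpha\Delta_k}$ that follows the same word. On this curve, (G3) at times $k$ and $k+1$ and (H2) give
\[
\omega^{-1}\le Ce^{\gamma\Delta_k},\qquad \|DF\|+\|D^2F\|\le Ce^{b\gamma\Delta_k}.
\]
Hence $\|A_k-A_k'\|\le Ce^{-\alpha\Delta_k/2}$.

A nonnegative matrix $B$ acts on nonnegative unit vectors with Lipschitz constant at most $|\det B|/\kappa(B)^2$. The determinant of $A_{k-1}\cdots A_j$ is at most $C/\omega(F^kx)$ in modulus. Telescoping gives
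\[
\|\xi_k-\xi_k'\|\le Ce^{\gamma\Delta_k}\sum_{j=n_1}^{k}\kappa(a_{[j,k)})^{-2}e^{-\alpha\Delta_j/2},
\]
where the term $j=n_1$ accounts for the initial vectors. We have $\kappa^{-2}\le\kappa^{-1/4}$ and $\Delta_k\le\Delta_j+k-j$. So by Lemma~\ref{lem:tile} each term of the sum is at most $Ce^{-\alpha(k-j)/8-\alpha\Delta_k/8}$. Thus $\|\xi_k-\xi_k'\|\le Ce^{(\gamma-\alpha/8)\Delta_k}$.

Both norms inside the logarithm are at least $1$. So the last term in the statement is at most $\|A_k-A_k'\|+\|A_k\|\,\|\xi_k-\xi_k'\|$. Take $\beta=\alpha/40$.
\end{proof}

\subsection{Markers and the Markov Property}

We say that a curve \emph{extends $s$ around} one of its points if it has length at least $s$ on each side of that point. We use the following elementary fact, and its mirror image.

\begin{itemize}
\item[(X)] Let $\Gamma$ be an increasing curve with slopes in $[\eta,1/\eta]$, let $\Gamma'$ be any decreasing curve, and put $C_0=2/\eta^2$. Suppose that $x\in\Gamma$, $x'\in\Gamma'$ and $\|x-x'\|\le\eps$, and that the curves extend $C_0\eps$ around these points. Then they meet within $C_0\eps$ of $x$ and of $x'$.
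\end{itemize}
Indeed, extend $\Gamma$ to a graph with the same slope bounds. The height above this graph is at most $\eps/\eta$ in modulus at $x'$, and it changes monotonically along $\Gamma'$ at rate at least $\eta$.

Let $N\ge3L$. A \emph{marker} is a window $a_{[-2N,2N]}$ that extends to a word $a_{[-4N,4N]}$ in which $0$ is regular. By (G3) there are finitely many markers. Their central subwindows of radius $3L$ range over a finite set independent of $N$. We choose constants in the following order.

By (G1) at the positions $|j|\le L$, the central cell of $a_{[-3L,3L]}$ is relatively compact in that of $a_{[-L,L]}$. Choose $\delta>0$, independent of $N$, so that the closed $2\delta$-neighbourhood of the first cell lies in the second.

By (G2) at position $0$, each of $a_{[-L,0)}$ and $a_{(0,L)}$ contains a strict letter. So by compactness there is $\eta\in(0,1)$ with the following property on that neighbourhood. Images of increasing vectors under $DF^L$ have slope in $[\eta,1/\eta]$, and images of decreasing vectors under $DF^{-L}$ have slope in $[-1/\eta,-\eta]$. Put $\eps_0=\eta^2\delta/20$.

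By Lemma~\ref{lem:tile}, choose $n_0\ge L$ so that $\kappa^\pm>\delta/\eps_0$ on regular blocks of length at least $n_0$. By Lemmas~\ref{lem:cell}(2) and~\ref{lem:tile}, choose $N\ge\max\{3L,n_0\}$ so that, for every marker, the central cell of $a_{[-N,N]}$ has diameter less than $\eps_0$. Finally, pick a point $z_\zeta\in X(\zeta)$ for each marker $\zeta$.

A \emph{$u$-curve at $\zeta$} is an increasing curve with slopes in $[\eta,1/\eta]$ that extends exactly $\delta$ around a point within $2\eps_0$ of $z_\zeta$.

\begin{lemma}\label{lem:ext}
Let $a_{[-N,n+N]}$ be a word in which $[0,n]$ is a regular block, with $n\ge n_0$. Suppose that its windows of radius $N$ at $0$ and $n$ are the centres of markers $\zeta$ and $\zeta'$.
\begin{itemize}
\item[(1)] Let $x$ follow $a_{[0,n)}$, with $\|x-z_\zeta\|\le\delta$ and $\|F^nx-z_{\zeta'}\|\le\delta$. Any increasing curve that extends $\eps_0$ around $x$ contains an arc, within $\eps_0$ of $x$, that follows $a_{[-L,n+L]}$ and whose image under $F^n$ extends exactly $\delta$ around $F^nx$. The same holds for decreasing curves through $F^nx$ and the map $F^{-n}$.
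\item[(2)] Every $u$-curve at $\zeta$ contains an arc that follows $a_{[-L,n+L]}$ and is mapped by $F^n$ onto a $u$-curve at $\zeta'$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Move along the curve on one side of $x$ for as long as the points follow $a_{[0,n)}$ and the image of the arc covered is shorter than $\delta$. This arc is shorter than $\eps_0$. The arc and its image therefore stay within $2\delta$ of $z_\zeta$ and $z_{\zeta'}$, so the arc follows $a_{[-L,n+L]}$. By (G1), for each $0\le k<n$ its $k$-th image lies in a compact subset of $D_{a_k}$. Hence its endpoint still follows $a_{[0,n)}$, and this is an open condition. So we can only have stopped because the image has length $\delta$. The backward statement is symmetric.

(2) Let $y$ follow $a_{[-N,n+N]}$, and apply (1) backwards to a horizontal segment through $F^ny$. We obtain a decreasing curve that extends $\delta$ around $y$, follows $a_{[0,n)}$, and has its image within $\eps_0$ of $F^ny$. By (X), it meets the given $u$-curve at a point $x$ within $0.3\delta$ of the middle of both curves. Then $\|F^nx-z_{\zeta'}\|<2\eps_0$. Apply (1) at $x$.
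\end{proof}

A \emph{path} of length $n\ge1$ from $\zeta$ to $\zeta'$ is a word $a_{[-2N,n+2N]}$ in which $[0,n]$ is a regular block and the windows of radius $2N$ at $0$ and $n$ are the markers $\zeta$ and $\zeta'$. Its \emph{core} is $a_{[0,n)}$. Paths are concatenated by overlapping a common marker. An \emph{edge} is a path that is not a concatenation of two paths. By (R1), a path decomposes uniquely into edges. The markers at the junctions of these edges are its \emph{interior vertices}.

\begin{proposition}\label{prop:markov}
Every bi-infinite concatenation of edges is the itinerary of exactly one point. Its regular times are exactly the junctions.
\end{proposition}

\begin{proof}
Starting at any junction, collect consecutive edges into groups, closing a group as soon as its length reaches $n_0$. The last edge of a group begins fewer than $N$ letters after the group does. So the group, with margins of length $N$, is a subword of that edge, and Lemma~\ref{lem:ext}(2) applies to it. Applying the lemma to each group in turn shows that every finite substring is a word.

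The central cells of the windows at $0$ are thus nonempty and nested. Their diameters tend to $0$ by Lemmas~\ref{lem:cell}(2) and~\ref{lem:tile}. By (G1), each of them contains the closure of a later one. So they intersect in one point. The junctions are regular by (R1), and by (R2) any other regular time would split an edge.
\end{proof}

For a path $w$ of length $n$, let $R(w)$ be the value of $R$ on its core. Let $J(w)$ be the supremum of $\|DF^n\|$ over the points following $w$. By Lemma~\ref{lem:dist}, $\|DF^n\xi\|\asymp J(w)$ for all increasing unit vectors $\xi$ and all points following $a_{[-L,n+L]}$. We give paths the weight
\[
\phi^*(w)=J(w)^{-t}e^{-pR(w)}.
\]
It is at most the $\phi$-weight of the core. It is multiplicative, up to a bounded factor, when a path is cut in two. Thin families of paths are defined using $\phi^*$, and Lemma~\ref{lem:thin}(2) holds for them with the same proof.

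\begin{lemma}\label{lem:paths}
The family of edges is thin, and the family of all paths is not thin. The same holds at all nearby $(t',p')$ with $\Pi(t',p')=0$.
\end{lemma}

\begin{proof}
Suppose that the core of a path has a regular position $k$ farther than $4N$ from its ends. If the window in \eqref{reg} at some $j\in[0,n]$ does not fit in the core, then $\Delta_j\le|j-k|$, and \eqref{reg} holds in the path anyway. So $k$ splits the path. Hence the cores of long edges lie in $\cN$, which is thin.

A word of large length $n$ outside $\cN$ contains a path $w$ of length at least $n/3$, by (R2). Its weight is at most $C\phi(u)\phi^*(w)\phi(v)$, where $u$ and $v$ are the parts before and after the core of $w$. If the paths were thin, $Z_n$ would decay exponentially, contrary to \eqref{root}. The last assertion follows in the same way, because $\cN$ stays thin.
\end{proof}

\subsection{Product Sets}

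Let $\cR_\zeta$ be the set of points of $\cR$ with marker $\zeta$. Let $\cI_\zeta$ be the set of paths from $\zeta$ to $\zeta$ without $\zeta$ as an interior vertex; we call them \emph{loops}. By Proposition~\ref{prop:markov}, (R2) and (R3), concatenation defines a bijection $\pi$ from $\cI_\zeta^\IZ$ onto the set of points of $\cR_\zeta$ that return to $\cR_\zeta$ infinitely often in both directions. It conjugates the shift to the first return map, and it is H\"older by Lemma~\ref{lem:dist}.

Through each point $x$ in the image of $\pi$ there passes a $u$-curve $W^u(x)$ all of whose points have the same past itinerary as $x$. To construct it, apply Lemma~\ref{lem:ext}(1) to the block from an earlier return time to $0$, let that time tend to $-\infty$, and take a uniform limit of the curves. By (G1) the limit has the required past. Stable curves $W^s(x)$ are obtained symmetrically.

Lemma~\ref{lem:dist} also shows that the images of the increasing cone from the remote past shrink to a line $E^u(x)$. For $\mathbf w=(w_i)\in\cI_\zeta^\IZ$ put
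\[
\Psi(\mathbf w)=\log\bigl\|DF^{|w_0|}|_{E^u(\pi\mathbf w)}\bigr\|,\qquad \Phi=-t\Psi-pR(w_0).
\]
By the same lemma, $\Psi$ varies by at most $Ce^{-\beta k}$ when the symbols $w_{-k},\dots,w_k$ are fixed, for every $k\ge0$. Moreover, the exponential of a Birkhoff sum of $\Phi$ is comparable to $\phi^*$ of the corresponding concatenation.

\subsection{The Connecting Lemma}

\begin{lemma}\label{lem:connect}
Let $Y$ be a compact subset of the union of the strict domains. Let $\cU$ be an infinite family of disjoint compact increasing curves in $Y$, and $\cV$ an infinite family of disjoint compact decreasing curves in $Y$. Assume that their lengths are bounded below, and that their absolute slopes are bounded away from $0$ and $\infty$. Then for every nonempty open $O\subset M$, some orbit segment of $F$ starts on a curve of $\cU$, passes through $O$, and ends on a curve of $\cV$.
\end{lemma}

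\begin{proof}
Take a compact neighbourhood $Y_1$ of $Y$ and a compact neighbourhood $Y_2$ of $Y_1$, with $\kappa^\pm(DF)\ge\Lambda>1$ on $Y_2$. Let $C_0$ be the constant in (X) for the given slopes, and put $C_1=8C_0\Lambda$.

Let $j_k(x)$ count the visits of $x$ to $Y_1$ during $[0,k)$. Call $x\in Y_1$ \emph{forward bad} if
\[
F^kx\in S_{C_1\eps\Lambda^{-j_k(x)}}\quad\text{for some }k\ge0.
\]
The point $x$ is determined by $F^kx$ and $j_k(x)$. So invariance of $m$ and (H3)(2) bound the measure of the forward bad points by $\sum_jC\eps\Lambda^{-j}\le C\eps$. Define \emph{backward bad} points in the same way, using $F^{-k}x$ and the visits during $[-k,0)$. They satisfy the same bound.

Choose $q$ curves from $\cU$. For small $\eps$, the $\eps$-neighbourhood of their middle thirds has measure at least $cq\eps$, with $c$ independent of $q$. Fix $q$ large and then $\eps$ small. The points of this neighbourhood that are not forward bad then form a set $E^+$ of positive measure. Similarly, $\cV$ gives a set $E^-$ of positive measure, consisting of points that are not backward bad.

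By ergodicity there are $x\in E^+$ and $n$ such that $F^nx\in E^-$ and $C_0\Lambda^{-j_n}\le1$, where $j_k=j_k(x)$. We may also require that an intermediate iterate lies at distance more than $3C_0\eps$ from the complement of $O$. Let $W\in\cU$ and $V\in\cV$ be the curves near $x$ and $F^nx$. We deform this orbit segment twice.

First, pull back a horizontal segment through $F^nx$, lengthening it on each side until its preimage extends $C_0\eps$ around $x$. At time $k$ each side has length at most $C_0\eps\Lambda^{-j_k}$. It cannot reach the boundary of a domain, because $x$ is not forward bad. By (X), the preimage meets $W$ at a point $x'$. We have $\|F^nx'-F^nx\|\le\eps$.

Next, move along $W$ on each side of $x'$ until the image under $F^n$ extends $2C_0\eps$ around $F^nx'$. At time $k$ each side has length at most $2C_0\eps\Lambda^{-(j_n-j_k)}$. Suppose that it reached the boundary of a domain at time $k$. The two arcs together would put $F^kx$ in $S_{\eps'}$, with
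\[
\eps'=C_1\eps\max\{\Lambda^{-j_k},\Lambda^{-(j_n-j_k)}\}.
\]
Then $x$ would be forward bad or $F^nx$ backward bad. So the deformation can be completed, and by (X) the image meets $V$. The resulting orbit segment stays within $3C_0\eps$ of that of $x$, so it passes through $O$.
\end{proof}

\section{Proof of Theorem \ref{thm:eq}}\label{sec:pf1}

\subsection{Preliminaries on Countable Full Shifts}

We use the following results of \cite{Sa99,Sa03,BS03} and \cite[Chapter 2]{MU03}. The two-sided case reduces to the one-sided case by Sinai's lemma (cf.~\cite{PSZ16}). Let $\Phi$ be a function on a countable full shift whose $k$-th variations are at most $Ce^{-ck}$ for all $k\ge0$.
\begin{itemize}
\item The pressure $\cQ$ of $\Phi$ is the supremum of the pressures over finite subalphabets. It is finite exactly when $\sum_w\sup_{[w]}e^\Phi<\infty$.
\item In that case there is a unique invariant Gibbs measure. It is mixing and positive on all cylinders, and it has finite entropy if $\Phi$ is integrable for it.
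\item An invariant measure $\nu$ with finite entropy and integrable $\Phi$ satisfies $h_\nu+\int\Phi\,d\nu\le\cQ$. Equality holds exactly for the Gibbs measure.
\item For a finite-dimensional linear family of such functions, $\cQ$ is real analytic in the interior of the set where it is finite. Its derivatives are the integrals against the Gibbs measure.
\end{itemize}

Ergodic measures $\mu$ charging $\cR_\zeta$ correspond to ergodic measures $\nu$ on $\cI_\zeta^\IZ$ with $\int R\,d\nu<\infty$. The formulas of Kac and Abramov give
\begin{equation}\label{abramov}
h_\nu+\int\Phi\,d\nu=\frac{h(\mu)-t\lambda(\mu)-p}{\mu(\cR_\zeta)}.
\end{equation}
Apply this to finite subalphabets and use \eqref{root}. We find that the pressure $\cQ_\zeta(t,p)$ of $\Phi$ on $\cI_\zeta^\IZ$ is at most $0$.

\subsection{Existence}

\begin{proposition}\label{prop:exist}
Let $V$ be a set of markers such that the paths with all interior vertices in $V$ do not form a thin family. Then there is an ergodic $\mu$ with $h(\mu)-t\lambda(\mu)=p$ that charges $\cR_\zeta$ only for $\zeta\in V$. In particular, $P(t)=p$ and an equilibrium state exists.
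\end{proposition}

\begin{proof}
We may assume that $V$ is minimal. It is nonempty because edges are thin. Take $\zeta\in V$. The paths with interior vertices in $V\setminus\{\zeta\}$ form a thin family; let $\cI$ be the set of loops at $\zeta$ in this family. Cut a path with interior vertices in $V$ at its first and last interior visits to $\zeta$. This shows that the concatenations of members of $\cI$ do not form a thin family.

Since $\cI$ is thin, its pressure $\cQ_\cI$ is finite and continuous near $(t,p)$. If $\cQ_\cI(t,p)<0$, then $\cQ_\cI(t,p-\sigma)<0$ for some $\sigma>0$. Then $\phi^*e^{\sigma R}$ would be summable over all concatenations, and they would be thin. So $\cQ_\cI(t,p)\ge0$.

Thinness at $(t-\sigma,p-\sigma)$ makes $\Psi$ and $R$ integrable for the Gibbs measure on $\cI^\IZ$. By \eqref{abramov}, the corresponding $\mu$ has $h(\mu)-t\lambda(\mu)\ge p$, and \eqref{root} gives equality. By Lemma~\ref{lem:paths}, the hypothesis holds for the set of all markers.
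\end{proof}

Every equilibrium state has $h(\mu)=P(t)+t\lambda(\mu)\ge P(t)+t\chi>0$.

\subsection{Uniqueness and Full Support}

If an ergodic equilibrium state charges $\cR_\zeta$, then by \eqref{abramov} and $\cQ_\zeta\le0$ it induces the Gibbs measure on $\cI_\zeta^\IZ$. So each marker is charged by at most one ergodic equilibrium state. That state also charges every marker lying on a loop at $\zeta$. Consequently, two ergodic equilibrium states coincide if, at some level, there are paths in both directions between markers that they charge. Any two markers charged by the same ergodic measure are joined by a path.

Let $\mu_1$ and $\mu_2$ be ergodic equilibrium states, possibly equal. By Lemma~\ref{lem:reg} they charge some sets $\cR_{\zeta_1}$ and $\cR_{\zeta_2}$ at level $L$. We use only typical points of these sets, by which we mean recurrent points with the following two properties.
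\begin{itemize}
\item Hyperbolic positions have density at least $2\eta_0$ in both time directions. This holds a.e.\ by Lemmas~\ref{lem:hyp} and~\ref{lem:thin}(3) and Birkhoff's theorem.
\item At every level, the orbit visits only those sets $\cR_\zeta$ that the measure charges.
\end{itemize}

Since the entropies are positive, there are infinitely many $\mu_1$-typical points $x_1$ with distinct pasts, and infinitely many $\mu_2$-typical points $x_2$ with distinct futures. The curves $W^u(x_1)$ are then disjoint, and so are the curves $W^s(x_2)$. Move the former forwards and the latter backwards, by at most $L$ steps, to a strict letter of the marker. The resulting families satisfy the hypotheses of Lemma~\ref{lem:connect}. So there is a point $y$ whose orbit passes through a given open set $O$, and whose itinerary agrees with that of some $x_1$ in the remote past and with that of some $x_2$ in the remote future. We shift the time origins of $x_1$ and $x_2$ to match that of $y$.

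For fixed $k$, every sufficiently large window of $y$ at $k$ is good. Indeed, (G2) follows from the densities. Then the central cells shrink to the interior point $F^ky$, which gives (G1) and (G3). For $k\le-k_0$, with $k_0$ large, the least good window of $x_1$ at $k$ is also a window of $y$, because its radius is at most $C+|k|/2$. So $\rho_k(y)\le\rho_k(x_1)$ for these $k$, and similarly $\rho_k(y)\le\rho_k(x_2)$ for $k\ge k_0$. It follows that
\[
\rho_k(y)\le L'+|k|/2\quad\text{for all }k,
\]
for some $L'\ge L$.

Let $k_1\le-2k_0$ be a regular time of $x_1$ at level $L$. The two bounds on $\rho_k(y)$ show that $k_1$ is regular for $y$ at every level at least $L'$. If $k_1$ is remote enough, $y$ and $x_1$ have the same marker there. The same holds in the future for $x_2$. So at every level at least $L'$, the itinerary of $y$ contains a path from a marker charged by $\mu_1$ to a marker charged by $\mu_2$. Exchanging the two measures gives a path back. Hence $\mu_1=\mu_2$, and we call this measure $\mu_t$.

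The path just found can be taken to contain an arbitrarily large window around the visit to $O$, and it extends to a concatenation of loops. The Gibbs measure is positive on cylinders, so $\mu_t(O)>0$. This proves (2). Note that so far we have used only the ergodicity of $m$.

\subsection{Analyticity}

Fix a level and a marker $\zeta$ charged by $\mu_t$. By Proposition~\ref{prop:exist} and uniqueness,
\begin{equation}\label{avoid}
\text{the paths without $\zeta$ as an interior vertex form a thin family.}
\end{equation}
In particular $\cI_\zeta$ is thin, so $\cQ_\zeta$ is real analytic near $(t,p)$, and $\partial_p\cQ_\zeta\le-1$.

Let $t'$ be close to $t$ and put $p'=P(t')$. Then $p'$ is close to $p$, and $\Pi(t',p')=0$ by Proposition~\ref{prop:exist} at $t'$. Keep the good windows and markers constructed for $t$. At $(t',p')$ the family in \eqref{avoid} is still thin, while the family of all paths is not. As in the proof of Proposition~\ref{prop:exist}, this gives $\cQ_\zeta(t',p')\ge0$. The opposite inequality follows from \eqref{abramov}. So
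\[
\cQ_\zeta(t',P(t'))=0
\]
near $t$, and $P$ is analytic by the implicit function theorem. The line $t'\mapsto h(\mu_t)-t'\lambda(\mu_t)$ supports $P$ at $t$, so $P'(t)=-\lambda(\mu_t)$. This proves (3).

It remains to show that $P(1)\le0$. Otherwise the construction applies with $t=1$ and $p>0$. Fix a $u$-curve at each marker. By Lemmas~\ref{lem:ext}(2) and~\ref{lem:dist}, a path $w$ of length $n\ge n_0$ is followed, along its core, by an arc of length at least $c/J(w)$ in one of these curves. Different cores give disjoint arcs, and there are finitely many markers. Hence $\sum_{|w|=n}J(w)^{-1}\le C$. Since $p>0$, all paths form a thin family, contrary to Lemma~\ref{lem:paths}. This proves (1). \qed

\section{Proof of Theorem \ref{thm:markov}}\label{sec:pf2}

Take $\zeta$ as in \eqref{avoid}, and put $\cI=\cI_\zeta$ and $\cR^*=\pi(\cI^\IZ)$. Part (1) was proved in Section~\ref{sec:markov}. The induced measure $\nu$ is Gibbs with pressure $0$, so $\nu[w]\asymp\phi^*(w)$. Since $\cI$ is thin near $(t,p)$, there is $\sigma>0$ with
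\begin{equation}\label{moment}
\int\bigl(J(w_0)e^{R(w_0)}\bigr)^\sigma\,d\nu<\infty.
\end{equation}
This is the exponential tail.

For $q\ge2$, consider the map $(x,i)\mapsto(Fx,i+R(a))$ on $M\times\IZ/q\IZ$. Its tower map is the product of $T$ with the rotation of $\IZ/q\IZ$. It has the same $P$ and $\chi$ as $T$, and it satisfies (H1)--(H4), except that its smooth measure is only ergodic. So it has a unique equilibrium state. The product of $\mu_t$ with the uniform measure is one, and is therefore ergodic. Hence $q$ cannot divide all return times. This proves (2).

\medskip\noindent\textbf{Distance to the singularities.} Let $x=\pi\mathbf w$, and let $J_*$ be the value of $J$ on the concatenation $w_0\cdots w_{n_0-1}$. Apply Lemma~\ref{lem:ext}(1) to this path and to a segment through $x$ with direction $(1,1)$. The resulting arc extends $c/J_*$ around $x$, by Lemma~\ref{lem:dist}.

Let $0\le k<|w_0|$. Since $\kappa^-\ge1$, both row sums of $\pm DF^k$ are at least $|\det DF^k|$. On the arc this determinant is at least $c$, because $\omega$ is bounded above and is bounded below near $z_\zeta$. So both endpoints of the $k$-th image of the arc differ from $F^kx$ by at least $c/J_*$ in each coordinate. By $+$convexity,
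\begin{equation}\label{far}
d(F^kx)\ge c/J_*.
\end{equation}
By \eqref{moment} and the Gibbs property, $J_*^\sigma$ is integrable. Thus \eqref{far} gives $\mu_t\{d<\eps\}\le C\eps^c$.

\medskip\noindent\textbf{Mixing.} Let $Y_n$ record the loop being traversed at time $n$ and the number of steps of $T$ since it began. This process generates $(T,\mu_t)$. We use Young's theorem \cite{Y99} for an expanding tower with aperiodic return times and exponential tails. It states that initial distributions on the base with uniformly log-H\"older densities converge to equilibrium in total variation at a uniform exponential rate. By the Gibbs property, the law of the future loops given all earlier ones is such a distribution. The remaining duration of the current loop has an exponential tail. So $(Y_n)$ is absolutely regular ($\beta$-mixing) at an exponential rate. In particular $\mu_t$ is Bernoulli \cite{FO70}.

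Let $f$ be an observable. Take two points at the same stage of $w_0$ that share the loops $w_{-k},\dots,w_k$. By Lemma~\ref{lem:dist}, \eqref{obs} and \eqref{far}, the values of $f$ at these points differ by at most
\[
C\min\bigl\{1,(R(w_0)J_*e^{-\beta k})^\theta\bigr\}.
\]
The $\mu_t$-integral of this bound is at most $Ce^{-ck}$. By \eqref{moment} and the Gibbs property, these $2k+1$ loops last at most $Ck$ steps outside a set of measure $Ce^{-ck}$. Therefore
\[
\bigl\|f-\mathbb E(f\mid Y_{-n},\dots,Y_n)\bigr\|_{L^1(\mu_t)}\le Ce^{-cn}.
\]
Together with the mixing rate of $(Y_n)$, this gives exponential decay of correlations. It also gives the central limit theorem by \cite[Theorem 18.6.3]{IL71}, which for bounded $f$ requires only that the strong mixing coefficients and these $L^1$ errors be summable. \qed

\section{Applications to Billiards}\label{sec:bil}

\subsection{Wojtkowski Tables}\label{sec:tables}

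Let $Q$ be a compact connected domain in the plane. We also allow a domain in the flat torus, if it has bounded free paths and no flat walls. The boundary consists of finitely many compact $C^3$ arcs, the \emph{walls}. They meet in pairs at their endpoints, the \emph{corners}, with interior angles in $[0,2\pi)$.\footnote{A smooth closed scatterer is given one artificial corner. The rays from a fixed point of a dispersing wall return to that point for only countably many directions, so an ergodic measure charging them is periodic. Periodic orbits meeting a dispersing wall are hyperbolic, hence countable. We put the corner away from them, and no invariant measure is lost.} On each wall the curvature $K$ is identically zero (flat), positive (dispersing) or negative (focusing). At least one wall is curved.

We use the standard coordinates $(s,\varphi)$ of arclength and reflection angle. On curved walls put
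\[
e=\cos\varphi/K,\qquad \omega=|e|,\qquad f=\max\{-e,0\}.
\]
A \emph{flight} is a piece of trajectory that starts on a curved wall, may reflect in flat walls, and ends at the next curved wall or at a corner. Let $\tau$ be its length, and let the subscripts $0$ and $1$ refer to its two ends. We call $Q$ a \emph{Wojtkowski table} if the following holds.

\medskip\noindent\textbf{(W)} A flight that ends transversally on a curved wall has $\tau>f_0+f_1$, unless it is a chord between focusing arcs of one circle. A flight that ends at a corner has $\tau\ge f_0$.

\medskip
For the exceptional chords, $\tau=f_0+f_1$. Condition (W) is automatic when there are no focusing walls. It also holds for Bunimovich's tables, in which each focusing wall is an arc of a circle whose disc lies in $Q$. There $\tau\ge2f_0$ and $\tau\ge2f_1$, and equality in both forces a chord of a single circle.

\subsection{Proof of Theorem \ref{thm:bil}}

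Let $M$ be the collision space over the curved walls, in the coordinates
\[
\Bigl(\int|K|\,ds,\ \operatorname{sign}(K)\,\varphi\Bigr).
\]
The domains $D_a$ are the components of the set of points whose flight ends on a curved wall without meeting a corner or a tangency. Let $F$ be the flight map, and let $R-1$ be the number of flat reflections. The neutral letters are those of the exceptional chords. Since the Liouville measure is mixing, $\hM$ has full measure in the collision space.

\medskip\noindent\textbf{Verification of (H1) and (H2).} The standard formula for the derivative \cite[Chapter 2]{CM06}, after unfolding the flat reflections, reads
\begin{equation}\label{DF}
DF=\pm\frac1{\omega_1}\begin{pmatrix}\tau+e_0&\tau\\ \tau+e_0+e_1&\tau+e_1\end{pmatrix},\qquad |\det DF|=\frac{\omega_0}{\omega_1}.
\end{equation}
By (W) the entries are nonnegative, and they are positive for strict letters. The column sums are $(2(\tau+e_0)+e_1)/\omega_1$ and $(2\tau+e_1)/\omega_1$. If $e_1>0$, both are at least $1$. If $e_1<0$, the same follows from $\tau+e_0\ge\omega_1$ and $\tau\ge\omega_1$. For strict letters both exceed $1$. Since $\kappa$ is the smaller column sum, this gives the bounds on $\kappa$. Those on $\kappa^-$ follow by exchanging the indices $0$ and $1$.

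The Liouville density is a constant multiple of $\omega$, which is Lipschitz. We have $\tau\le CR$ and $\|\nabla\tau\|\le C(1+\|DF\|)$. So \eqref{DF} gives (H2) with $b=3$.

\medskip\noindent\textbf{Verification of (H3)(1).} Let $\cS_n$ be the set of $x\in M$ whose flight meets a corner or a tangency after fewer than $n$ flat reflections. It is closed in $M$, and a domain $D_a$ with $R(a)=n$ is a component of its complement. We claim that each $x\in\cS_n$ lies on a non-increasing graph in $\cS_n$ that is defined on both sides of $x$.

Let $q$ be the first singular contact of the trajectory. If $q$ is not a corner, it is a tangency with a dispersing wall, and we take the nearby tangent rays. If $q$ is a corner, rotate the incoming ray slightly about $q$, in either sense. The rotated ray is unobstructed near $q$, unless a dispersing wall ending at $q$ runs tangentially alongside the ray on that side. In that case we take the rays tangent to this wall instead.

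Trace these rays back through the preceding regular reflections. We obtain a $C^1$ curve through $x$ contained in $\cS_n$. For a tangent vector $\xi$ to this curve, the transverse displacement of the ray vanishes at the contact, at distance $\ell>0$ from the start. This means that
\[
(\ell+e_0)\xi_1+\ell\xi_2=0.
\]
Here $\ell+e_0\ge0$ by (W); for a tangency, pass to the limit from transversal collisions. The claim follows.

Since $\cS_n$ is closed, such a graph continues in both directions to the boundary of the rectangle, which it separates. So if the box of two points of $M\setminus\cS_n$ in increasing position meets $\cS_n$, the points lie in different components. Hence $D_a$ is $+$convex. By time reversal, $FD_a$ is $-$convex.

\medskip\noindent\textbf{Verification of (H3)(2).} Let $x\in S_\eps$, and let $x'$ be the limit point of the corresponding curve $\Gamma$. The points for which $x'\in\partial M$ have measure $O(\eps)$. Otherwise $x'\in\cS_{R(a)}$, and the line carrying some link of its flight passes through a corner or is tangent to a dispersing wall. Such lines form finitely many rectifiable curves in the space of lines.

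Along $\Gamma$, both endpoints of the unfolded flight move by $O(\eps)$, and its direction changes by at most $\eps$. So the corresponding link of $x$ lies on a line within $O(\eps)$ of those curves. The Liouville measure projects to the standard area on lines with bounded multiplicity. Hence the collisions whose outgoing line has this property form a set of measure $O(\eps)$. The first entry into this set during the flight is an injective, measure preserving map. So $m(S_\eps)\le C\eps$.

\medskip\noindent\textbf{Verification of (H4).} On neutral letters $\varphi$ is constant and the motion is a rotation of the circle, so the entropy is zero. It remains to prove the counting bounds for analytic walls.

Replace the curved walls by broken lines just outside $Q$. A series of flat reflections in $Q$ is then a trajectory in a polygon. Polygonal billiards have zero topological entropy \cite{Ka87,GH97}: the number of sequences of $n$ sides is $e^{o(n)}$.

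Fix one such sequence of flat walls, followed by a curved wall. The points of $M$ with this itinerary are described by $O(n)$ conditions, one for each link. Each says that an isometric image of the initial line lies in one of finitely many globally subanalytic sets. By Basu's theorem \cite[Theorem 2.2]{Ba10}, $n$ members of a fixed definable family in an o-minimal structure cut the plane into $O(n^2)$ connected pieces. (It is stated for closed families, but every definable set is a Boolean combination of closed ones.) So the number of letters with $R(a)=n$ is $e^{o(n)}$.

Along a neutral word, each iterate of $F$ is affine modulo the length of the circle, and the $k$-th has $O(k)$ affine branches. The same theorem bounds the number of neutral words of length $n$ by a polynomial in $n$.

\medskip\noindent\textbf{Observables.} The angle $\varphi_j$ at a flat reflection is an affine function of $x\in D_a$ with gradient $(\pm1,\pm1)$. It stays in $(-\pi/2,\pi/2)$ on $D_a$. So $\cos\varphi_j\ge c\,d(x)$ on the ball of radius $d(x)/2$ about $x$, and $\|DT^j\|\le CR(a)/d(x)$ there. Thus H\"older functions on the collision space satisfy \eqref{obs}.

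\medskip\noindent\textbf{Conclusion.} The only invariant measures not carried by $\hM$ are those whose orbits meet only flat walls. They have zero entropy and zero exponent. If one exists, then nearby orbits have arbitrarily long flights, so $R$ is unbounded and $\chi=0$. In that case $t_c=1$ and $P>0$ on $(0,1)$. So these measures do not affect the conclusions of Theorems~\ref{thm:eq} and~\ref{thm:markov}.

Finally, suppose that $\inf\lambda=0$. Then $\chi=0$, and $0\le P(t)\le P(1)=0$ for $t\ge1$. The left derivative of $P$ at $1$ is at most $-\lambda(m)<0$. \qed

\medskip
We close with the comparison to \cite{BD22}. A finite horizon Sinai billiard with $C^3$ scatterers has finitely many letters and no neutral ones, so Theorem~\ref{thm:bil} applies. By \eqref{DF}, $\chi\ge\log\Lambda_0$, where $\Lambda_0=1+2\tau_{\min}K_{\min}$. The threshold in \cite{BD22} is $t_*=\sup\{t:P(t)>-t\log\Lambda_0\}$. Hence $t_c\ge t_*$.

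\end{document}
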